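\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\vp}{\varepsilon}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vt}{\,\overline{\otimes}\,}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\begin{document}

\begin{center}
{\LARGE A BICOMMUTANT THEOREM FOR NONAMENABLE\\[4pt]
SUBALGEBRAS OF ULTRAPRODUCT II$_1$ FACTORS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
A separable amenable subalgebra of an ultraproduct II$_1$ factor equals its relative bicommutant, and Popa asked whether this characterizes amenability. We show that it does not. We construct a nonamenable separable II$_1$ factor $M$ satisfying $(M'\cap M^\omega)'\cap M^\omega=M$, and in every ultraproduct II$_1$ factor we find free group factors that equal their relative bicommutants. We also determine which separable algebras admit an embedding of this kind, and prove that a version with coefficients characterizes the Haagerup property of II$_1$ factors.
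\end{abstract}

\noindent 2020 AMS Classification: 46L10, 46L54, 46M07

\section{Introduction}\label{intro}

Von Neumann's bicommutant theorem recovers an operator algebra from the operators that commute with it, and one may ask for the same conclusion inside other large algebras. For C$^*$-algebras the known answers are very uniform. Voiculescu \cite{Vo} showed that every separable unital C$^*$-subalgebra of the Calkin algebra equals its relative bicommutant, and Farah \cite{Fa} proved this in norm ultraproducts of primitive unital C$^*$-algebras. Our subject is the tracial version. Fix a free ultrafilter $\omega$ on $\mathbb{N}$. An \emph{ultraproduct II$_1$ factor} is a tracial ultraproduct $\bM=\prod_\omega M_n$ of finite factors with $\lim_\omega\dim M_n=\infty$. For a von Neumann subalgebra $B\subseteq\bM$ we write
\[
B^c=B'\cap\bM,\qquad B^{cc}=(B'\cap\bM)'\cap\bM .
\]
The equality $B^{cc}=B$ can fail badly. If $M$ is a II$_1$ factor without property $\Gamma$, then its relative bicommutant in $M^\omega$ is all of $M^\omega$.

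Popa \cite[Section 2]{Po14} proved that $B^{cc}=B$ whenever $B$ is separable and amenable, and he posed the converse. The problem has a general form and a special form.
\begin{itemize}
\item[(P1)] If $B$ is a separable subalgebra of an ultraproduct II$_1$ factor and $B^{cc}=B$, must $B$ be amenable?
\item[(P2)] Is the hyperfinite factor $R$ the only separable II$_1$ factor $M$ for which $(M'\cap M^\omega)'\cap M^\omega=M$?
\end{itemize}
Positive answers would fit with other descriptions of amenability by means of ultrapowers, such as those of Connes \cite{Co} and Jung \cite{Ju}. We know of no earlier nonamenable example for either question. Popa calls $B^{cc}$ the bicentralizer of $B$. It is a different object from the one in Connes' bicentralizer problem for type III$_1$ factors, for which see \cite{HM}.

Both questions have negative answers. Our main result, Theorem \ref{main}, settles (P2) with an explicit crossed product of $L(\F_\infty)$ by a locally finite group. Theorem \ref{free} shows that (P1) fails in \emph{every} ultraproduct II$_1$ factor, including $R^\omega$ and the ultraproducts of matrix algebras, and that $B$ may be taken to be a free group factor. We then identify what the bicommutant condition does detect. By Theorem \ref{rigid}, a separable algebra has an embedding with $B^{cc}=B$ exactly when it has no noncompact subset with relative property (T). This includes all separable algebras with the Haagerup property. By Theorem \ref{haag}, a separable II$_1$ factor has the Haagerup property exactly when it has an embedding for which the bicommutant theorem holds with coefficients.

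The column form of our averages comes from the Galois correspondence of Cameron and Smith \cite{CS}. They determine the C$^*$-algebras between $A$ and $A\rtimes_{\alpha,r}G$ by using averages of the form $\sum_i a_i^*x\alpha(a_i)$, where $\sum_i a_i^*a_i=1$, to remove unwanted Fourier coefficients. Averaging over columns rather than unitaries gives a large supply of maps, which on a matrix algebra includes all the unital completely positive ones. We regard $B^{cc}$ as an unknown intermediate algebra between $B$ and $\bM$. Proposition \ref{average} shows that trace preserving column averages which converge to the identity on $B$ also do so on $B^{cc}$. It then suffices to find such averages whose ranges lie in $B$. For this they need only be compact, rather than of finite rank, and this is why amenability is not required.

Several further ingredients are borrowed. Replacing a column by a random linear combination of its entries is a device of Haagerup \cite{Ha}. Our factor is a free Bogoljubov crossed product, a construction studied in \cite{HS}, and its compact maps are Voiculescu's second quantizations \cite{VDN}. The finite groups used for Theorem \ref{free} are those of Arzhantseva, Guentner and \v{S}pakula \cite{AGS}. In the last section we rely on Shlyakhtenko's semicircular systems \cite{Sh} and on a theorem of Ding, Kunnawalkam Elayavalli and Peterson \cite{DKP}.

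Section \ref{prelim} contains the estimates for column averages and a lemma on finite quotients of free groups. The averaging criterion and the answers to (P1) and (P2) are in Section \ref{results}, and the two characterizations are in Section \ref{char}.

\section{Preliminary lemmas}\label{prelim}

Each von Neumann algebra below carries a faithful normal tracial state $\tau$, and inclusions are unital and trace preserving. We write $\langle x,y\rangle=\tau(y^*x)$ and $[x,y]=xy-yx$, and $E_B$ is the trace preserving conditional expectation onto $B$. Separable means having separable predual. Pointwise convergence of maps refers to $\|\cdot\|_2$ unless stated otherwise.

A \emph{Markov map} on $M$ is a unital, trace preserving, completely positive map $\phi:M\to M$. Such a map is normal and extends to a contraction on $L^2(M)$. Put
\[
e_\phi(x)=\mathrm{Re}\,\langle x-\phi(x),x\rangle,\qquad x\in M.
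\]
Since $\phi$ is a $*$-preserving contraction on $L^2(M)$, we have $e_\phi(x^*)=e_\phi(x)$ and
\begin{equation}\label{energy}
\tfrac12\|x-\phi(x)\|_2^2\le e_\phi(x)\le\|x\|_2\,\|x-\phi(x)\|_2 .
\end{equation}
The next definition is a tracial version of \cite[Definition 2.1]{CS}.

\begin{defn}\label{defav}
A \emph{balanced column} over $M$ is a finite tuple $a=(a_1,\ldots,a_k)$ from $M$ with $\sum_ia_i^*a_i=\sum_ia_ia_i^*=1$. It defines a Markov map
\[
\Phi_a(x)=\sum_{i=1}^k a_i^*xa_i,\qquad x\in M.
\]
An \emph{averaging map} on $M$ is a Markov map that is the pointwise limit of a net of maps $\Phi_a$. An \emph{internal averaging map} on $\prod_\omega M_n$ is one of the form $(x_n)\mapsto(\Phi_n(x_n))$, where each $\Phi_n$ is an averaging map on $M_n$.
\end{defn}

\begin{lem}\label{supply}
\begin{itemize}
\item[(i)] A composition of averaging maps on $M$ is an averaging map.
\item[(ii)] If $Q\subseteq M$ is a von Neumann subalgebra, then $E_{Q'\cap M}$ is a pointwise limit of convex combinations of the maps $x\mapsto u^*xu$, with $u\in Q$ unitary. In particular it is an averaging map.
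\item[(iii)] If $M$ is a factor, $A\subseteq M$ is a matrix subfactor, and $\phi$ is a Markov map on $A$, then $\phi\circ E_A$ is an averaging map on $M$.
\end{itemize}
\end{lem}

\begin{proof}
(i). The map $\Phi_a\circ\Phi_b$ comes from the balanced column $(b_ja_i)_{i,j}$. All the maps are $\|\cdot\|_2$-contractions, so we may pass to limits.

(ii). Given $x_1,\ldots,x_k\in M$, consider the closed convex hull in $L^2(M)^k$ of the tuples $(u^*x_iu)_i$. Its unique element of minimal norm is fixed by conjugation by every unitary of $Q$, so its entries lie in $L^2(Q'\cap M)$. The projection onto $L^2(Q'\cap M)^k$ is constant on the hull, so this element is $(E_{Q'\cap M}(x_i))_i$. A convex combination $\sum_jt_ju_j^*xu_j$ comes from the balanced column $(\sqrt{t_j}\,u_j)_j$.

(iii). As in \cite[Lemma 2.7]{CS}, Choi's theorem \cite{Ch} gives $a_i\in A$ with $\phi(x)=\sum_ia_i^*xa_i$ for $x\in A$. This column is balanced because $\phi$ is unital and trace preserving. Since $M=A\otimes(A'\cap M)$ and $A'\cap M$ is a factor, we have $A=(A'\cap M)'\cap M$. Now apply (i) and (ii) to $\Phi_a\circ E_A$.
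\end{proof}

The following lemma converts a commutator estimate for single operators into an estimate for columns. Its constants do not depend on the length of the column. The randomization in the proof follows \cite{Ha}.

\begin{lem}\label{random}
Let $\delta>0$, and let $x,b_1,\ldots,b_m\in M$ be contractions such that
\begin{equation}\label{random.1}
\|[h,x]\|_2^2\le\delta+m\sum_{j=1}^m\|[h,b_j]\|_2^2
\end{equation}
for all self-adjoint contractions $h\in M$. Then each averaging map $\Phi$ on $M$ satisfies
\begin{equation}\label{random.2}
e_\Phi(x)\le18\sqrt\delta+2m\sum_{j=1}^me_\Phi(b_j).
\end{equation}
\end{lem}

\begin{proof}
Inequality \eqref{random.2} passes to pointwise limits, so we may assume that $\Phi=\Phi_a$. Expanding the squares gives
\[
\sum_i\|[a_i,z]\|_2^2=2e_\Phi(z),\qquad
\sum_i\|[a_i^*,z]\|_2^2=2e_\Phi(z^*)=2e_\Phi(z),\qquad z\in M.
\]
Let $\zeta_i$ be independent random variables, uniformly distributed on the unit circle. Put $w=\sum_i\zeta_ia_i$ and $y=(w+w^*)/2$. The variables $\zeta_i,\overline{\zeta_i}$ form an orthonormal family, and so
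\begin{equation}\label{random.3}
\Ex\,\|[y,z]\|_2^2=e_\Phi(z),\qquad z\in M.
\end{equation}
Also $\|y\|_4\le\|w\|_4$, whence
\begin{equation}\label{random.4}
\Ex\,\tau(y^4)\le\Ex\,\tau(w^*ww^*w)
=\sum_{i,j}\tau(a_i^*a_ia_j^*a_j)+\sum_{i\ne j}\tau(a_i^*a_ja_j^*a_i)\le2 .
\end{equation}

Let $t=\delta^{-1/4}$ and define $f(s)=\max\{-t,\min\{s,t\}\}$ for $s\in\mathbb{R}$. Left and right multiplication by $y$ are commuting self-adjoint operators on $L^2(M)$, and $f$ is $1$-Lipschitz. The joint functional calculus therefore gives $\|[f(y),z]\|_2\le\|[y,z]\|_2$ for $z\in M$. Taking $h=f(y)/t$ in \eqref{random.1}, we obtain
\[
\|[f(y),x]\|_2^2\le t^2\delta+m\sum_{j=1}^m\|[y,b_j]\|_2^2 .
\]
Since $|s-f(s)|\le s^2/t$, we also have $\|[y-f(y),x]\|_2^2\le4\tau(y^4)/t^2$. Thus
\[
\|[y,x]\|_2^2\le2t^2\delta+8\tau(y^4)/t^2+2m\sum_{j=1}^m\|[y,b_j]\|_2^2 .
\]
Take expectations and use \eqref{random.3} and \eqref{random.4} to reach \eqref{random.2}.
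\end{proof}

Whenever $B\subseteq\prod_\omega M_n$ is separable, we fix a $\|\cdot\|_2$-dense sequence $(b_j)$ in its unit ball, and contractions $b_{j,n}\in M_n$ with $b_j=(b_{j,n})_n$. If $B\subseteq M\subseteq M^\omega$, we take $b_{j,n}=b_j$. The larger algebras $\tilde M_n$ in the next lemma are needed only in Section \ref{char}.

\begin{lem}\label{uniform}
Let $B\subseteq\bM=\prod_\omega M_n$ be separable, and let $M_n\subseteq\tilde M_n$. Suppose that $x_n\in\tilde M_n$ are contractions and that $x=(x_n)\in\prod_\omega\tilde M_n$ commutes with $B'\cap\bM$. Given $\delta>0$, there exist $m\ge1$ and $S\in\omega$ such that
\begin{equation}\label{uniform.1}
\|[h,x_n]\|_2^2\le\delta+m\sum_{j=1}^m\|[h,b_{j,n}]\|_2^2
\end{equation}
for all $n\in S$ and all contractions $h\in M_n$.
\end{lem}

\begin{proof}
Let $T_m$ be the set of $n\ge m$ for which some contraction in $M_n$ violates \eqref{uniform.1}. If the lemma fails, then every $T_m$ belongs to $\omega$. For $n\in\bigcup_mT_m$, let $m(n)$ be the largest $m$ with $n\in T_m$, and let $h_n$ violate \eqref{uniform.1} for $m=m(n)$. Put $h_n=0$ for the other $n$. Then $\lim_\omega m(n)=\infty$, and for $n\in\bigcup_mT_m$,
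\[
\|[h_n,x_n]\|_2^2>\delta,\qquad\sum_{j=1}^{m(n)}\|[h_n,b_{j,n}]\|_2^2\le\frac4{m(n)} .
\]
So $(h_n)$ lies in $B'\cap\bM$ and does not commute with $x$, a contradiction.
\end{proof}

Our last lemma is a form of the construction in \cite{AGS}, and we include the short proof. The word length on the free group $\F_d$ is denoted by $|\cdot|$.

\begin{lem}\label{covers}
Given integers $d\ge2$ and $\ell\ge1$, there exist a finite group $K$, a surjective homomorphism $\theta:\F_d\to K$ and a function $\psi:K\to\{0,1,2,\ldots\}$ with the following properties:
\begin{itemize}
\item[(i)] $\theta(w)\ne1$ whenever $1\le|w|\le\ell$,
\item[(ii)] $\psi(\theta(w))\le|w|$ for all $w\in\F_d$,
\item[(iii)] if $\psi(g)\le\ell$, then $g=\theta(w)$ for some $w$ with $|w|=\psi(g)$,
\item[(iv)] $g\mapsto\rho^{\psi(g)}$ is positive definite for $0<\rho<1$.
\end{itemize}
\end{lem}

\begin{proof}
Let $s_1,\ldots,s_d$ be the free generators. By residual finiteness, there is a homomorphism $w\mapsto\bar w$ onto a finite group $Q$ with $\bar w\ne1$ for $1\le|w|\le\ell$. Consider the Cayley graph with vertex set $Q$ and edge set $\mathcal{E}=Q\times\{1,\ldots,d\}$, in which $(q,i)$ joins $q$ to $q\bar s_i$. The label of a cycle is a reduced word with trivial image in $Q$, so every cycle has more than $\ell$ edges.

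Let $V$ be the group of subsets of $\mathcal{E}$ under symmetric difference, on which $Q$ acts by left translation. Define $\theta:\F_d\to V\rtimes Q$ by $\theta(s_i)=(\{(1,i)\},\bar s_i)$. Then $\theta(w)=(c(w),\bar w)$, where $c(w)$ is the set of edges crossed an odd number of times by the path that starts at $1$ and is labeled by $w$. Put $K=\theta(\F_d)$, and let $\psi(c,q)$ be the cardinality of $c$. Properties (i) and (ii) are clear.

Suppose that $g=(c,q)\in K$ and $\psi(g)\le\ell$. Then $c$ contains no cycle. Its vertices of odd degree are $1$ and $q$ if $q\ne1$, and there are none if $q=1$. A tree with at least one edge has at least two leaves, and it is a path if it has only two. So either $g=1$, or $c$ is a path from $1$ to $q$. In the latter case the label $w$ of this path satisfies $\theta(w)=g$ and $|w|=\psi(g)$. This proves (iii).

For $g=(c,q)$ and $g'=(c',q')$, the number $\psi(g^{-1}g')$ is the cardinality of $c\,\triangle\,c'$. Thus $\rho^{\psi(g^{-1}g')}$ is a product over $\mathcal{E}$ of kernels pulled back from the positive matrix $\left(\begin{smallmatrix}1&\rho\\ \rho&1\end{smallmatrix}\right)$, which proves (iv).
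\end{proof}

\section{Main bicommutant results}\label{results}

We begin with the averaging criterion on which both constructions rest.

\begin{pro}\label{average}
Let $B\subseteq\bM=\prod_\omega M_n$ be separable, and let $(\Phi_k)$ be a sequence of internal averaging maps on $\bM$ that converges pointwise to the identity on $B$. Then it converges pointwise to the identity on $B^{cc}$. If, in addition, $\Phi_k(\bM)\subseteq B$ for every $k$, then $B^{cc}=B$.
\end{pro}

\begin{proof}
Let $x\in B^{cc}$ be a contraction, represented by contractions $x_n$. Given $\delta>0$, choose $m$ and $S$ by Lemma \ref{uniform}. Apply Lemma \ref{random} in $M_n$ for each $n\in S$ and take the limit along $\omega$. This gives
\[
e_{\Phi_k}(x)\le18\sqrt\delta+2m\sum_{j=1}^me_{\Phi_k}(b_j),\qquad k\ge1 .
\]
By \eqref{energy}, $\limsup_k\|x-\Phi_k(x)\|_2^2\le36\sqrt\delta$. As $\delta$ was arbitrary, the first statement follows. If each $\Phi_k(x)$ lies in $B$, then $x=E_B(x)\in B$.
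\end{proof}

We recall the properties of the free Gaussian functor that we need \cite[Section 2.6]{VDN}. To a separable real Hilbert space $H$ it assigns a von Neumann algebra $\Gamma(H)\cong L(\F_{\dim H})$, generated by semicircular elements $s(\xi)$, $\xi\in H$. The map $\xi\mapsto s(\xi)$ is real linear and isometric for $\|\cdot\|_2$. The space $L^2(\Gamma(H))$ is the full Fock space $\mathcal{F}(H)=\bigoplus_{p\ge0}H_{\mathbb{C}}^{\otimes p}$. Each contraction $T$ on $H$ induces a Markov map $\Gamma(T)$, which acts on $\mathcal{F}(H)$ as $\mathcal{F}(T)=\bigoplus_pT^{\otimes p}$. An orthogonal operator $T$ induces the automorphism $s(\xi)\mapsto s(T\xi)$, and the projection onto a closed subspace $H_0$ induces the conditional expectation onto $\Gamma(H_0)$.

Let $H=L^2_{\mathbb{R}}(\{0,1\}^{\mathbb{N}})$, with the fair coin measure. For a finite set $I\subseteq\mathbb{N}$ we have
\[
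H=L^2_{\mathbb{R}}(\{0,1\}^I)\otimes L^2_{\mathbb{R}}(\{0,1\}^{\mathbb{N}\setminus I}).
\]
Let $H_I$ be the finite dimensional space of functions that depend only on the coordinates in $I$, and let $P_I$ be the projection onto it. Let $G_I$ be the finite group of operators $A\otimes1$, where $A$ is a signed permutation matrix indexed by $\{0,1\}^I$. Then $G_I$ preserves $H_I$, and
\begin{equation}\label{meet}
P_IP_J=P_{I\cap J},\qquad G_I\cap G_J=G_{I\cap J}.
\end{equation}
For the second equality, note that an element of $G_I\cap G_J$ acts only on the tensor factors indexed by $I\cap J$, and that $A\otimes1$ is a signed permutation matrix only if $A$ is.

The union $G=\bigcup_IG_I$ is a countable locally finite group of orthogonal operators on $H$, so it acts on $\Gamma(H)$. Define
\begin{equation}\label{defM}
M=\Gamma(H)\rtimes G,
\end{equation}
with canonical unitaries $u_g$, $g\in G$. The subalgebras $M_I=\sum_{g\in G_I}\Gamma(H_I)u_g$ have dense union in $M$. The conditional expectation $E_I$ onto $M_I$ is given by
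\begin{equation}\label{defE}
E_I(xu_g)=1_{G_I}(g)\,\Gamma(P_I)(x)\,u_g,\qquad x\in\Gamma(H),\ g\in G,
\end{equation}
and \eqref{meet} shows that $E_IE_J=E_{I\cap J}$. The next proof is the argument of the Hewitt--Savage zero-one law.

\begin{lem}\label{HSlem}
For each finite set $I\subseteq\mathbb{N}$, we have $(M_I'\cap M)'\cap M=M_I$. Consequently $E_I$ is an averaging map on $M$.
\end{lem}

\begin{proof}
A finitely supported permutation $\sigma$ of $\mathbb{N}$ acts on $H$ by permuting coordinates, and this action is an element of $G$, also written $\sigma$. We have $u_\sigma M_Ju_\sigma^*=M_{\sigma(J)}$. If $\sigma$ fixes $I$ pointwise, then it fixes $H_I$ pointwise and commutes with $G_I$, so $u_\sigma\in M_I'\cap M$.

Let $y\in(M_I'\cap M)'\cap M$ and $\vp>0$. Choose a finite set $J\supseteq I$ with $\|y-E_J(y)\|_2<\vp$. Then choose $\sigma$ fixing $I$ pointwise, with $J\cap\sigma(J)=I$. Since $y$ commutes with $u_\sigma$, we also have $\|y-E_{\sigma(J)}(y)\|_2<\vp$. Hence
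\[
\|y-E_I(y)\|_2\le\|y-E_J(y)\|_2+\|E_J(y-E_{\sigma(J)}(y))\|_2<2\vp ,
\]
and so $y\in M_I$. The reverse inclusion is clear, and the last statement follows from Lemma \ref{supply} (ii).
\end{proof}

\begin{thm}\label{main}
The algebra $M$ of \eqref{defM} is a separable nonamenable II$_1$ factor, and
\[
(M'\cap M^\omega)'\cap M^\omega=M
\]
for every free ultrafilter $\omega$ on $\mathbb{N}$.
\end{thm}

\begin{proof}
Fix $k\ge1$ and let $I=\{1,\ldots,k\}$. Let $f_k$ be the function on $\{0,1\}^{\mathbb{N}}$ that equals $-1$ when the coordinates $k+1,\ldots,2k$ are all $1$, and equals $1$ otherwise. Its integral is $\rho_k=1-2^{1-k}\in[0,1)$. Multiplication by $f_k$ is an element $g_k\in G$. Since $f_k$ depends only on coordinates outside $I$, the operator $g_k$ commutes with $G_I$ and $P_Ig_kP_I=\rho_kP_I$. Define
\[
\Psi_k(y)=E_I\big(u_{g_k}E_I(y)u_{g_k}^*\big),\qquad y\in M.
\]
This is an averaging map by Lemmas \ref{HSlem} and \ref{supply} (i). From \eqref{defE},
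\begin{equation}\label{main.1}
\Psi_k(xu_g)=1_{G_I}(g)\,\Gamma(\rho_kP_I)(x)\,u_g,\qquad x\in\Gamma(H),\ g\in G.
\end{equation}
Thus $\Psi_k$ acts on $L^2(M)=\mathcal{F}(H)\otimes\ell^2(G)$ as the tensor product of $\mathcal{F}(\rho_kP_I)$ with the projection onto $\ell^2(G_I)$. The operator $(\rho_kP_I)^{\otimes p}$ has finite rank and norm $\rho_k^p$, and $G_I$ is finite, so $\Psi_k$ is compact on $L^2(M)$. As $k\to\infty$, the operators $\rho_kP_{\{1,\ldots,k\}}$ converge strongly to $1$ and the groups $G_{\{1,\ldots,k\}}$ increase to $G$. Hence $\Psi_k\to\id$ pointwise on $M$.

Let $\Phi_k$ be the internal averaging map $(x_n)\mapsto(\Psi_k(x_n))$ on $M^\omega$. If the $x_n$ are contractions, then the elements $\Psi_k(x_n)$ lie in a $\|\cdot\|_2$-compact subset of the unit ball of $M$, so they converge along $\omega$ to an element of $M$. Therefore $\Phi_k(M^\omega)\subseteq M$, and Proposition \ref{average} gives $(M'\cap M^\omega)'\cap M^\omega=M$.

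It remains to check the other properties of $M$. A central element $z$ is fixed by every averaging map. Since $\rho_1=0$, equation \eqref{main.1} gives $z=\Psi_1(z)=\sum_g\lambda_gu_g$, a finite sum with scalar coefficients. Then
\[
0=[z,s(\xi)]=\sum_g\lambda_g\,s(g\xi-\xi)\,u_g,\qquad\xi\in H,
\]
which forces $\lambda_g=0$ for $g\ne1$. So $M$ is a finite factor, and it is clearly separable. It contains $\Gamma(H)\cong L(\F_\infty)$, so it is of type II$_1$ and is not amenable.
\end{proof}

Theorem \ref{main} answers both (P1) and (P2). We now show that (P1) cannot be rescued by restricting the ambient ultraproduct.

\begin{thm}\label{free}
Let $\bM=\prod_\omega M_n$ be any ultraproduct II$_1$ factor and let $2\le d<\infty$. There is a subfactor $B\subseteq\bM$ isomorphic to $L(\F_d)$ such that $(B'\cap\bM)'\cap\bM=B$.
\end{thm}

\begin{proof}
For $\ell\ge1$, let $N_\ell$ be the order of the group supplied by Lemma \ref{covers}. Let $k_n$ be the matrix size of $M_n$, with $k_n=\infty$ if $M_n$ is of type II$_1$. Let $\ell(n)$ be the largest $\ell\le n$ with $N_\ell^2\le k_n$. This is defined for all $n$ in a member of $\omega$, the other indices may be ignored, and $\lim_\omega\ell(n)=\infty$. Write $K_n,\theta_n,\psi_n$ for the data of Lemma \ref{covers} with $\ell=\ell(n)$.

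If $k_n<\infty$, then $M_n$ has a projection of trace at least $1-k_n^{-1/2}$ whose rank is divisible by $|K_n|$. Compressing by these projections does not change the ultraproduct. So we may assume that every $M_n$ contains $A_n=\mathcal{B}(\ell^2(K_n))$ as a unital subfactor. Let $\lambda$ denote the left regular representation of $K_n$, which generates $L(K_n)\subseteq A_n$. Define
\[
\pi(w)=\big(\lambda(\theta_n(w))\big)_n\in\bM,\qquad w\in\F_d .
\]
By Lemma \ref{covers} (i), $\tau(\pi(w))=0$ for $w\ne1$. Thus the unitaries $\pi(w)$ generate a copy $B$ of $L(\F_d)$.

Fix $0<\rho<1$. By Lemma \ref{covers} (ii) and (iv), the multiplier $\lambda(g)\mapsto\rho^{\psi_n(g)}\lambda(g)$ is a Markov map on $L(K_n)$. Lemma \ref{supply} (iii) then shows that
\[
\Phi_{\rho,n}(x)=\sum_{g\in K_n}\rho^{\psi_n(g)}\langle x,\lambda(g)\rangle\,\lambda(g),\qquad x\in M_n,
\]
is an averaging map on $M_n$. Let $\Phi_\rho$ be the resulting internal averaging map on $\bM$. It multiplies $\pi(w)$ by a scalar in $[\rho^{|w|},1]$, so $\Phi_\rho\to\id$ pointwise on $B$ as $\rho\to1$.

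Now let $x=(x_n)\in\bM$, with each $x_n$ a contraction, and fix $p\ge1$. The terms of $\Phi_{\rho,n}(x_n)$ with $\psi_n(g)>p$ have a sum of $\|\cdot\|_2$-norm at most $\rho^p$. When $\ell(n)\ge p$, Lemma \ref{covers} (iii) shows that every remaining $g$ has the form $\theta_n(w)$ with $|w|\le p$. So there are scalars $\gamma_{w,n}$ of modulus at most $1$ with
\[
\Big\|\Phi_{\rho,n}(x_n)-\sum_{|w|\le p}\gamma_{w,n}\lambda(\theta_n(w))\Big\|_2\le\rho^p .
\]
Taking limits along $\omega$, we see that $\Phi_\rho(x)$ is within $\rho^p$ of $\sum_{|w|\le p}(\lim_\omega\gamma_{w,n})\pi(w)\in B$. Since $p$ was arbitrary, $\Phi_\rho(x)\in B$. Apply Proposition \ref{average} along a sequence $\rho\to1$ to obtain $B^{cc}=B$.
\end{proof}

\begin{rem}\label{conseq}
(i)\quad For the factor of Theorem \ref{main}, the center of $M'\cap M^\omega$ is $M^c\cap M^{cc}=M^c\cap M=\mathbb{C}1$. Also $M'\cap M^\omega\ne\mathbb{C}1$, since $M\ne M^\omega$. So the central sequence algebra of $M$ is a nontrivial factor, like that of $R$.

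\medskip
\noindent(ii)\quad The choice of embedding matters, as one expects from \cite{Ju}. Let $B$ be a separable nonamenable II$_1$ factor, and let $\iota_1,\iota_2$ be its two embeddings into $B*B$. Embed $B$ in $\mathbb{M}_2(B*B)^\omega$ by $b\mapsto\mathrm{diag}(\iota_1(b),\iota_2(b))$. As an $\iota_1(B)$-$\iota_2(B)$ bimodule, $L^2(B*B)$ is a multiple of the coarse bimodule, so it has no almost central unit vectors \cite{Co}. Thus $B^c$ consists of diagonal matrices, and $\mathrm{diag}(1,0)\in B^{cc}\setminus B$. For II$_1$ factors, then, amenability is equivalent to the bicommutant theorem for \emph{all} embeddings.
\end{rem}

\section{Rigidity and the Haagerup property}\label{char}

In this section we determine which algebras satisfy the bicommutant theorem for \emph{some} embedding. The obstruction is Popa's relative property (T) \cite{Po06}, formulated for subsets as de Cornulier \cite{Cor} did for groups.

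\begin{defn}\label{defrigid}
Let $B$ be separable. A subset $X$ of its unit ball is \emph{rigid} if every sequence of Markov maps on $B$ that converges pointwise to the identity converges uniformly on $X$ in $\|\cdot\|_2$. The algebra $B$ has the \emph{Haagerup property} if its identity map is the pointwise limit of a sequence of Markov maps that are compact on $L^2(B)$ (see \cite{Jo}).
\end{defn}

Sets that are precompact for $\|\cdot\|_2$ are rigid. If $B$ has the Haagerup property, then there are no other rigid sets, since a rigid set is uniformly approximated by its images under compact maps.

We will need a factor in which Markov maps on $B$ are measured by commutators. The $L^2$-adjoint $\phi^*$ of a Markov map is again a Markov map, and $\phi$ is \emph{symmetric} if $\phi=\phi^*$. For symmetric $\phi$, Shlyakhtenko \cite{Sh} constructed a tracial von Neumann algebra generated by $B$ and a self-adjoint element $s$ such that
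\begin{equation}\label{semi}
\|s\|\le2,\qquad E_B(sbs)=\phi(b),\quad b\in B.
\end{equation}

\begin{lem}\label{universal}
Each separable $B$ is contained in a separable II$_1$ factor $M$ with the following property. Let $N$ be any tracial von Neumann algebra, and let $x\in(M\vt N)^\omega$ be a contraction that commutes with $(B'\cap M^\omega)\otimes1$. Then $x$ is represented by contractions $x_n\in B\vt N$, and for each $\delta>0$ there exist $m\ge1$ and $S\in\omega$ such that
\begin{equation}\label{universal.1}
e_{\phi\otimes\id}(x_n)\le\delta+m\sum_{j=1}^me_\phi(b_j)
\end{equation}
for all $n\in S$ and all Markov maps $\phi$ on $B$.
\end{lem}

\begin{proof}
Since $L^2(B)$ is separable, there is a pointwise dense sequence $(\phi_i)_{i\ge0}$ in the set of symmetric Markov maps on $B$. We may take $\phi_0=\tau(\cdot)1$. Let $B_i$ be the algebra generated by $B$ and an element $s_i$ satisfying \eqref{semi} for $\phi_i$. Let $P$ be the free product of the $B_i$ with amalgamation over $B$, and put
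\[
M=(B\vt R)*_BP .
\]
Let $\mathcal{K}\subseteq L^2(M)$ be the closed span of the reduced words that begin and end in $P\ominus B$. Then, as $R$-bimodules,
\[
L^2(M)\ominus L^2(B\vt R)\cong L^2(B\vt R)\otimes_B\mathcal{K}\otimes_BL^2(B\vt R)\cong L^2(R)\otimes\mathcal{K}\otimes L^2(R).
\]
This is a multiple of the coarse bimodule, so it has no nonzero $R$-central vector. Hence $R'\cap M=R'\cap(B\vt R)=B$. A central element $z$ of $M$ therefore lies in $B$, and
\[
z=E_B(zs_0^2)=E_B(s_0zs_0)=\tau(z)1 .
\]
So $M$ is a separable II$_1$ factor.

Let $x=(x_n)$ be as in the statement, with each $x_n$ a contraction. We have $(R\otimes1)'\cap(M\vt N)=B\vt N$, so Lemma \ref{supply} (ii) gives
\[
\|x_n-E_{B\vt N}(x_n)\|_2\le\sup\{\|[u\otimes1,x_n]\|_2:u\in R\text{ unitary}\}.
\]
The right hand side tends to $0$ along $\omega$ because $R^\omega\subseteq B'\cap M^\omega$. Thus we may take $x_n\in B\vt N$.

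Expanding the square and using \eqref{semi}, we find that
\[
\|[s_i\otimes1,y]\|_2^2=2e_{\phi_i\otimes\id}(y),\qquad y\in B\vt N.
\]
Apply Lemma \ref{uniform} with $\tilde M_n=M\vt N$ and $\delta/2$ in place of $\delta$, and take $h=s_i/2$. This gives \eqref{universal.1} for every $\phi_i$, and hence for every symmetric $\phi$ by density. The general case follows, since neither side changes when $\phi$ is replaced by $(\phi+\phi^*)/2$.
\end{proof}

\begin{thm}\label{rigid}
For a separable tracial von Neumann algebra $B$, the following are equivalent:
\begin{itemize}
\item[(i)] $B$ has an embedding into some ultraproduct II$_1$ factor for which $B^{cc}=B$,
\item[(ii)] there is a separable II$_1$ factor $M\supseteq B$ with $(B'\cap M^\omega)'\cap M^\omega=B$,
\item[(iii)] every rigid subset of the unit ball of $B$ is precompact for $\|\cdot\|_2$.
\end{itemize}
In particular, these conditions hold if $B$ has the Haagerup property.
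\end{thm}

\begin{proof}
Clearly (ii) implies (i).

\medskip
\noindent(iii)$\Rightarrow$(ii). Let $M$ be given by Lemma \ref{universal}, and suppose that $B^{cc}\ne B$ in $M^\omega$. Then $B^{cc}$ contains a nonzero contraction $x$ with $E_B(x)=0$. By that lemma with $N=\mathbb{C}$, we have $x=(x_n)$ for contractions $x_n\in B$. Let $m_k$ and $S_k$ satisfy \eqref{universal.1} for $\delta=1/k$. Choose $n_k\in S_1\cap\cdots\cap S_k$ so that $y_k=x_{n_k}$ satisfies
\[
\|y_k\|_2\ge\|x\|_2/2,\qquad|\langle y_k,b_j\rangle|\le1/k\quad(j\le k).
\]
The sequence $(y_k)$ tends weakly to $0$ and is bounded below in $\|\cdot\|_2$, so it is not precompact.

Let $(\phi_i)$ be any sequence of Markov maps that converges pointwise to the identity. For each $k$, \eqref{universal.1} gives $\limsup_i\sup_{l\ge k}e_{\phi_i}(y_l)\le1/k$, while $e_{\phi_i}(y_l)\to0$ for each $l<k$. By \eqref{energy}, $\{y_k:k\ge1\}$ is rigid. This contradicts (iii).

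\medskip
\noindent(i)$\Rightarrow$(iii). Let $B\subseteq\bM=\prod_\omega M_n$, and suppose that $B$ has a rigid set that is not precompact. This set contains a sequence that converges weakly and stays a fixed distance from its limit. Subtracting the limit and dividing by $2$, we obtain a rigid set of contractions $y_k\in B$ with $y_k\to0$ weakly and $\|y_k\|_2>c>0$. We will construct an element of $B^{cc}\setminus B$.

A unitary $u\in\bM$ defines a Markov map $\phi_u(b)=E_B(u^*bu)$ on $B$, and $\|[u,b]\|_2^2=2e_{\phi_u}(b)$ for $b\in B$. We claim that for each $i\ge1$ there is an $m_i$ such that
\begin{equation}\label{rigid.1}
\|[u,y_k]\|_2^2\le\frac1i+m_i\sum_{j=1}^{m_i}\|[u,b_j]\|_2^2
\end{equation}
for all $k$ and all unitaries $u\in\bM$. Otherwise, for some $i$, there would be unitaries $u_m$ with $\sum_{j\le m}\|[u_m,b_j]\|_2^2\le4/m$ and $\sup_k\|[u_m,y_k]\|_2^2>1/i$. By \eqref{energy}, the maps $\phi_{u_m}$ would converge to the identity pointwise but not uniformly on $\{y_k\}$, contrary to rigidity.

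Represent $y_k$ by contractions $y_{k,n}\in M_n$. Let $S_k$ be the set of $n\ge k$ for which the following hold:
\begin{itemize}
\item[(a)] $\|[u,y_{k,n}]\|_2^2\le2/i+m_i\sum_{j=1}^{m_i}\|[u,b_{j,n}]\|_2^2$ for all $i\le k$ and all unitaries $u\in M_n$,
\item[(b)] $|\langle y_{k,n},b_{j,n}\rangle-\langle y_k,b_j\rangle|\le1/k$ for all $j\le k$,
\item[(c)] $\|y_{k,n}\|_2>c$.
\end{itemize}
Conditions (b) and (c) hold on a member of $\omega$. So does (a), since otherwise a sequence of unitaries violating it for a fixed $i$ would define a unitary in $\bM$ violating \eqref{rigid.1}. Thus $S_k\in\omega$.

For $n\in\bigcup_kS_k$, let $k(n)$ be the largest $k$ with $n\in S_k$, so that $\lim_\omega k(n)=\infty$. Put $y=(y_{k(n),n})_n\in\bM$. Each unitary $u\in B^c$ lifts to a sequence of unitaries, and (a) gives $\|[u,y]\|_2^2\le2/i$ for all $i$. Hence $y\in B^{cc}$. By (b) and the weak convergence of $(y_k)$, the element $y$ is orthogonal to $B$, and it is nonzero by (c). So (i) fails.
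\end{proof}

Finally, we allow coefficients. For $B\subseteq M$ and a tracial von Neumann algebra $N$, let $B\vt N^\omega$ denote the von Neumann subalgebra of $(M\vt N)^\omega$ generated by $B\otimes1$ and $1\otimes N^\omega$. We consider the equality
\begin{equation}\label{coeff}
\big((B'\cap M^\omega)\otimes1\big)'\cap(M\vt N)^\omega=B\vt N^\omega ,
\end{equation}
which is the bicommutant theorem when $N=\mathbb{C}$. The inclusion $\supseteq$ always holds.

We use the following result. A II$_1$ factor $B$ has the \emph{compact approximation property} \cite{AD} if its identity map is the point-ultraweak limit of a net of normal completely positive maps $\psi_k$ such that $b\mapsto\psi_k(b)\xi$ is a compact operator from $B$ to $L^2(B)$ for each $\xi\in L^2(B)$. By density it suffices to check compactness for $\xi=1$. It is proved in \cite{DKP} that this property is equivalent to the Haagerup property.

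\begin{thm}\label{haag}
For a separable II$_1$ factor $B$, the following are equivalent:
\begin{itemize}
\item[(i)] $B$ has the Haagerup property,
\item[(ii)] there is a separable II$_1$ factor $M\supseteq B$ satisfying \eqref{coeff} for all $N$,
\item[(iii)] there is a II$_1$ factor $M\supseteq B$ satisfying \eqref{coeff} for $N=L^\infty[0,1]$.
\end{itemize}
\end{thm}

\begin{proof}
Clearly (ii) implies (iii).

\medskip
\noindent(i)$\Rightarrow$(ii). Take $M$ from Lemma \ref{universal}, and let $x$ be a contraction in the left hand side of \eqref{coeff}. Given $\delta>0$, let $x_n$, $m$ and $S$ be as in that lemma. Choose a Markov map $\phi$ that is compact on $L^2(B)$ and satisfies $m\sum_{j\le m}e_\phi(b_j)<\delta$. By \eqref{universal.1} and \eqref{energy},
\[
\|x_n-(\phi\otimes\id)(x_n)\|_2\le2\sqrt\delta,\qquad n\in S.
\]
By compactness, there are orthonormal elements $v_1,\ldots,v_p\in B$ such that the projection $P$ onto their span satisfies $\|(1-P)\phi\|<\delta$ on $L^2(B)$. Thus, for $n\in S$, the element $x_n$ is within $2\sqrt\delta+\delta$ of $\sum_iv_i\otimes c_{i,n}$, where
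\[
c_{i,n}=(\tau\otimes\id)\big((v_i^*\otimes1)(\phi\otimes\id)(x_n)\big)\in N .
\]
These sequences are bounded in norm, so $x$ is within $2\sqrt\delta+\delta$ of $B\vt N^\omega$. As $\delta$ was arbitrary, \eqref{coeff} holds.

\medskip
\noindent(iii)$\Rightarrow$(i). Let $(P_m)$ be finite rank projections on $L^2(B)$ that increase strongly to $1$. Fix $k\ge1$, and let $\mathcal{D}$ be the set of Markov maps $\phi$ on $B$ with $\|\phi(b_j)-b_j\|_2\le2^{-k}$ for $j\le k$. This set is convex and is compact in the point-ultraweak topology. We claim that there is an $m$ such that, for every finitely supported probability measure $\mu$ on the unit ball of $B$, some $\phi\in\mathcal{D}$ satisfies
\begin{equation}\label{haag.1}
\int\big(\|\phi(b)\|_2^2-m\|P_mb\|_2^2\big)\,d\mu(b)\le1/k .
\end{equation}

Suppose not. For each $m$, realize an offending measure as the distribution of a step function on $[0,1]$. This gives a contraction $x_m\in B\vt N$ with
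\begin{equation}\label{haag.2}
\|(P_m\otimes1)x_m\|_2^2\le1/m,\qquad\|(\phi\otimes\id)(x_m)\|_2^2>1/k\quad(\phi\in\mathcal{D}).
\end{equation}
The first inequality shows that $x=(x_m)$ is orthogonal to $B\vt N^\omega$. By \eqref{coeff} and Lemma \ref{supply} (ii), there are unitaries $u_i\in B'\cap M^\omega$ and a convex combination with
\[
\Big\|\sum_it_i(u_i^*\otimes1)x(u_i\otimes1)\Big\|_2^2<1/k .
\]
Lift each $u_i$ to unitaries $u_{i,m}\in M$ and put $\phi_m(b)=\sum_it_iE_B(u_{i,m}^*bu_{i,m})$. For all $m$ in a member of $\omega$, we have $\phi_m\in\mathcal{D}$ and $\|(\phi_m\otimes\id)(x_m)\|_2^2<1/k$. This contradicts \eqref{haag.2} and proves the claim.

The left hand side of \eqref{haag.1} is convex and lower semicontinuous in $\phi$, and is affine in $\mu$. By the minimax theorem \cite{Fan}, a single map $\chi_k\in\mathcal{D}$ satisfies \eqref{haag.1} for all $\mu$. Taking point masses, we obtain
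\begin{equation}\label{haag.3}
\limsup_{i\to\infty}\|\chi_k(y_i)\|_2^2\le1/k
\end{equation}
whenever $(y_i)$ is a sequence of contractions in $B$ that tends weakly to $0$.

For $l\ge j$ we have $\|\chi_l(b_j)-b_j\|_2\le2^{-l}$. Therefore the pointwise limits
\[
\psi_k=\lim_{l\to\infty}\chi_k\chi_{k+1}\cdots\chi_l
\]
exist and are Markov maps, and $\|\psi_k(b_j)-b_j\|_2\le2^{1-k}$ for $j\le k$. So $\psi_k\to\id$ pointwise. Let $(y_i)$ be a sequence of contractions tending weakly to $0$, and let $l\ge k$. The contractions $\psi_{l+1}(y_i)$ also tend weakly to $0$, and $\psi_k=\chi_k\cdots\chi_l\psi_{l+1}$. By \eqref{haag.3}, $\limsup_i\|\psi_k(y_i)\|_2^2\le1/l$. Since $l$ was arbitrary, $\|\psi_k(y_i)\|_2\to0$. Hence $\psi_k$ maps the unit ball of $B$ to a $\|\cdot\|_2$-precompact set. Thus $B$ has the compact approximation property, and (i) follows from \cite{DKP}.
\end{proof}

\begin{rem}\label{last}
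(i)\quad If $B$ has a diffuse subalgebra with relative property (T), then the unit ball of that subalgebra is rigid and is not precompact. By Theorem \ref{rigid}, $B^{cc}\ne B$ for every embedding of $B$ into an ultraproduct II$_1$ factor. This applies to property (T) factors of type II$_1$ and to $L(\mathbb{Z}^2\rtimes SL_2(\mathbb{Z}))$, \cite{Po06}.

\medskip
\noindent(ii)\quad We have not determined whether condition (iii) of Theorem \ref{rigid} is strictly weaker than the Haagerup property. Nor do we know whether every separable algebra with the Haagerup property is contained in a separable II$_1$ factor $M$ with $(M'\cap M^\omega)'\cap M^\omega=M$.
\end{rem}

\end{document}
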